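\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}

\title{Curves on which a strongly stable bundle becomes projectively trivial}
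\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a strongly stable vector bundle on a smooth polarized projective variety $(X,H)$ of dimension $n\ge2$ in characteristic $p$. We prove that any finite subset of $X$ lies on an integral curve, numerically proportional to $H^{n-1}$, on whose normalization $E$ is strongly semistable. Over $\Fp$, the bundle becomes projectively trivial on a finite cover of this curve. The same construction gives the Mehta--Ramanathan theorem for strong semistability, for generic complete intersections of sufficiently divisible degrees. It also shows that a semistable sheaf on a complex projective manifold with virtually solvable fundamental group is strongly semistable modulo almost all primes.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n\ge 2$ over an algebraically closed field $k$ of characteristic $p>0$, and let $H$ be an ample divisor. A torsion free sheaf is \emph{strongly (semi)stable} if all its Frobenius pull-backs are slope (semi)stable. The restriction theorem of Mehta and Ramanathan \cite{MR} applies to each of these pull-backs, but the degree which it requires grows with the power of Frobenius. This leaves the following questions.
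\begin{enumerate}
\item Does a strongly stable bundle stay strongly semistable on some curve which is defined over $k$ and numerically proportional to $H^{n-1}$?
\item Does a strongly semistable sheaf stay strongly semistable on a generic complete intersection curve?
\item When is a semistable sheaf on a complex variety strongly semistable modulo almost all primes?
\end{enumerate}

Over $\Fp$, the first question asks for a curve mapping to $X$ on which the bundle is projectively trivial \cite{LS}. Such trivializations are the source of the complete families of space curves in \cite{Be}. Restriction theorems for strong semistability are known for sheaves of rank less than the dimension \cite{Ma}, for homogeneous bundles on projective space \cite{Tr}, for sheaves with vanishing Chern classes \cite{L3}, and under restrictions on the slopes of the cotangent bundle of $X$ \cite{L2}. Brenner showed that no such theorem holds for all smooth curves of large degree \cite{Br1}. The third question goes back to Miyaoka \cite{Mi}. Shepherd-Barron obtained positive results in rank two \cite{SB}, while on curves infinitely many primes can be bad \cite{Br2}. In this paper we answer the first two questions affirmatively, and the third under a condition on the fundamental group alone. We do so by finding special curves on which the bundle has a filtration that makes strong semistability evident.

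In \S2, we collect the facts we need and attach to a bundle a principal bundle $P$ with connected reductive structure group. This is a version of the holonomy group of \cite{BK,BP}.

In \S3, we show that if a rational space of divisor classes contains no nonzero pseudoeffective class, then it is orthogonal to an \emph{irreducible} curve through prescribed points. The proof combines the orthogonality estimate of \cite{BDPP} with a degree argument.

In \S4, we apply this to the tautological classes on a flag bundle of $P$. The main point is that these classes are not pseudoeffective. For projective bundles in characteristic zero, results of this kind are due to Nakayama \cite{Na}, Druel \cite{Dr} and H\"oring--Peternell \cite{HP}. We follow their plan of studying the base locus, but we cannot use nefness over a general curve, since that is what we want to prove. We use heights of Chow forms instead, and obtain the following two theorems.

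\begin{theo}\label{thmA}
Let $E$ be a strongly stable vector bundle of rank $r$ on $X$. More generally, let $E$ be a vector bundle such that some Frobenius pull-back has a filtration by subbundles with strongly stable quotients of equal slope. Then every finite subset of $X(k)$ lies on an integral curve $C$, numerically proportional to $H^{n-1}$, such that $E$ is strongly semistable on the normalization of $C$.

If $k=\Fp$, there are a smooth projective curve $C'$, a surjection $f:C'\to C$ and a line bundle $N$ on $C'$ such that $f^*E\cong N^{\oplus r}$.
\end{theo}

\begin{theo}\label{thmB}
Suppose that $H$ is the hyperplane class of a projective embedding of $X$, and let $E$ be any strongly semistable torsion free sheaf. There is an integer $m_0>0$ such that $E$ is strongly semistable on the geometric generic complete intersection curve of degrees $m_1,\dots,m_{n-1}$ whenever $m_0$ divides all the $m_i$. If $k$ is uncountable, the same holds for a very general such curve over $k$.
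\end{theo}

In \S5, we use the same curves in characteristic zero.

\begin{theo}\label{thmC}
Let $(X,H)$ be a polarized complex projective manifold of dimension at least two. Suppose that every finite dimensional unitary representation of $\pi_1(X)$ has virtually abelian image, as happens when $\pi_1(X)$ is finite or virtually solvable. Let $E$ be a slope semistable torsion free sheaf, and choose a model of $(X,H,E)$ over a finitely generated subring $R\subset\CC$. Then the reduction of $E$ is strongly semistable at all closed points of a dense open subset of $\operatorname{Spec}R$.
\end{theo}

The curves in Theorem \ref{thmA} may be singular, and none of our degrees is effective. We do not prove Theorem \ref{thmA} when the stable factors fail to be locally free, and we do not prove Theorem \ref{thmB} for all sufficiently large degrees.

\section{Strong semistability and monodromy}

From now on $k$ is either algebraically closed of characteristic $p>0$, with absolute Frobenius $F$, or $k=\CC$. In the second case all Frobenius maps are to be omitted. An open subset is \emph{big} if its complement has codimension at least two. A bundle on a big open subset of $X$ is identified with its reflexive extension. We suppress pull-backs of divisor classes.

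\subsection{Strongly semistable sheaves}
Put $L_{\max}(\cF)=\lim p^{-e}\mu_{\max}(F^{e*}\cF)$, and $L_{\max}=\mu_{\max}$ over $\CC$. We use the following results.

\begin{enumerate}
\item[(F1)] Modulo torsion, tensor products and symmetric powers of strongly semistable sheaves are strongly semistable \cite{RR}, \cite[\S6]{L1}. The Harder--Narasimhan factors of $F^{e*}\cF$ are strongly semistable for large $e$ \cite[Theorem 2.7]{L1}. Hence for vector bundles
\[
\mu_{\max}\Big(\bigotimes_j\Sym^{u_j}\cF_j\Big)\le\sum_j u_jL_{\max}(\cF_j).
\]
\item[(F2)] A strongly semistable reflexive sheaf with $c_1=0$ satisfies $c_2H^{n-2}\ge0$ \cite[Theorem 3.2]{L1}. If equality holds, it is locally free and nef \cite[Theorem 4.1, Proposition 5.1]{L3}.
\item[(F3)] A bundle $\cF$ on a smooth curve is strongly semistable if and only if $\End\cF$ is nef. In degree zero this is equivalent to $\cF$ being nef \cite{Mi}. Over $\Fp$, a strongly semistable bundle of degree zero becomes trivial on a finite cover \cite{LS}.
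\item[(F4)] Given a stable torsion free sheaf, its restriction to any smooth member of $|aH|$ on which it is torsion free is stable, provided $a$ is large \cite[Theorem 5.2]{L1}.
\end{enumerate}

\subsection{The monodromy group}
Let $E$ be a reflexive sheaf of rank $r$ which is a direct sum of strongly stable sheaves of equal slope. Let $U$ be its locally free locus, whose complement has codimension at least three. If $P$ is a principal $G$-bundle and $V$ is a finite dimensional $G$-module, $P(V)$ denotes the associated vector bundle.

\begin{lemm}\label{mono}
After replacing $E$ by a Frobenius pull-back and $X$ by a connected finite \'etale cover, the projective frame bundle of $E|_U$ has a reduction $P$ to a connected reductive group $G\subset PGL_r$ with the following properties.
\begin{enumerate}
\item Every $P(V)$ is strongly semistable of slope $0$.
\item If $N$ is a line bundle of degree $0$, every nonzero section of $P(V)\otimes N$ lies in $P(\ell)\otimes N$ for some $G$-stable line $\ell\subset V$.
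\item If $V$ is irreducible, then $P(V)$ is stable.
\end{enumerate}
These properties persist on further connected finite \'etale covers.
\end{lemm}

\begin{proof}
Call a principal bundle on a big open set \emph{balanced} if all associated vector bundles are semistable of slope $0$. They are then strongly semistable, since Frobenius twists of modules are modules. The projective frame bundle is balanced by (F1). Indeed, every $PGL_r$-module is a subquotient of a sum of tensor powers of $\mathfrak{gl}_r$, and all $PGL_r$-modules have trivial determinant.

Consider all balanced reductions to smooth connected subgroups $G\subset PGL_r$ over big open sets, allowing Frobenius pull-backs and \'etale covers. Choose one with $\dim G$ minimal. It remains minimal on further \'etale covers, so we may take the cover to be Galois. Property (1) holds by definition.

For (2), the pair $(P,N)$ gives a balanced bundle $\tilde P$ for $\tilde G=G\times\mathbb{G}_m$, and the section gives an equivariant map $\tilde P\to V$. Let $O$ be the closure of its image, and let $O'\subsetneq O$ be closed and invariant. Choose a finite dimensional submodule $J\subset k[V]$ generating the ideal of $O'$. Evaluation is a nonzero map $\tilde P(J)\to\cO_X$, which is surjective in codimension one by semistability. So the section avoids $O'$ over a big open set. An invariant rational function on $O$ therefore gives a regular function on a big open set, and is constant. By Rosenlicht's theorem $O$ has an open orbit $\tilde G/G_1$, where $G_1$ is the stabilizer scheme of a nonzero vector $v$. The section then defines a reduction $P_1$ to $G_1$ over a big open set.

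The orbit is quasi-affine, so homogeneous bundles on it are globally generated. Thus every $G_1$-module, and also its dual, is a quotient of a $\tilde G$-module. It follows that $P_1$ is balanced. Projection identifies $G_1$ with the stabilizer of the line $kv$ in $G$. Its image $G_2$ under a high power of the Frobenius endomorphism of $PGL_r$ is smooth, and $P_1$ induces a balanced $G_2$-reduction of the corresponding pull-back of $E$. By purity of the branch locus, this reduces to the identity component $G_2^0$ on a finite \'etale cover of $X$. The last reduction is balanced, because each $G_2^0$-module is a summand of a $G_2$-module. Minimality gives $\dim G_1=\dim G$, so $kv$ is $G$-stable. This proves (2). We get (3) by applying (2) to the determinant of a subsheaf of slope $0$.

It remains to prove that $G$ is reductive. On our Galois cover $E$ is still polystable over a big open set, since the socle of the pull-back of a stable summand is Galois invariant and descends. A nonzero $G$-stable subspace $V_1\subset k^r$ defines a subsheaf of $E$ with the same slope, as $P(\Hom(V_1,k^r))$ has slope $0$. A projector onto this subsheaf is a section of $P(\mathfrak{gl}_r)$. By (2), its kernel gives a $G$-stable complement to $V_1$. So the preimage of $G$ in $GL_r$ has a faithful semisimple module, and $G$ is reductive. Now $PGL_r/G$ is affine, and hence the reduction extends to all of $U$.
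\end{proof}

We fix $G$ and $P$ as in the lemma, and write $G'$ for the derived group of $G$.

\subsection{Generic surfaces}
We may assume that $H$ is the pull-back of a hyperplane by a finite unramified map from $X$ to a projective space. This assumption survives the passage to an \'etale cover. For $\ba=(a_1,\dots,a_{n-2})$, let $K$ be the function field of the space of tuples of hypersurfaces of degrees $a_i$. Let $S\subset U_K$ be the surface cut out by the generic tuple, and put $\bar S=S_{\bar K}$. By Bertini's theorem $\bar S$ is smooth and connected. If $n=2$, then $S=X$. We write $\ba\gg0$ to mean that $a_1$ is large, $a_2$ is large in terms of $a_1$, and so on.

Brackets $\langle\ \rangle$ denote intersection numbers over $K$ divided by $\prod a_i$. We compute slopes on $S$ with them. The incidence variety is a product of projective bundles over $X$, and $S$ is its generic fiber over the space of tuples. So $\Pic X\to\Pic S$ is surjective, and
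\begin{equation}\label{integer}
\langle N\cdot H\rangle\in\ZZ\qquad\text{for all }N\in\Pic S .
\end{equation}
As a localization of a smooth $k$-variety, $S$ has an exact sequence of vector bundles
\begin{equation}\label{omega}
0\to\Omega_X|_S\to\Omega_{S/k}\to\Omega_{S/X}\to0 .
\end{equation}
The ideal of a point of projective space is generated by linear forms. Hence the bundle of forms of degree $a_i$ vanishing at a variable point becomes globally generated after a twist by $H$. The dual of $\Omega_{S/X}$ is a quotient of the sum of these bundles. Therefore, for every $\ba$, the bundle $\Omega_{S/X}$ is a subbundle of a sum of copies of $\cO_S(H)$.

\begin{lemm}\label{surface}
Let $V$ be a $G$-module and $\delta>0$. The following hold for $\ba\gg0$.
\begin{enumerate}
\item $L_{\max}(P(V)|_{\bar S})\le\delta H^n$.
\item If $N\in\Pic S$ and $\langle N\cdot H\rangle\le0$, every section of $P(V)\otimes N$ on $S$ lies in $P(V^{G'})\otimes N$.
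\end{enumerate}
\end{lemm}

\begin{proof}
By (F4), applied to Jordan--H\"older factors, any given (semi)stable sheaf restricts to a (semi)stable sheaf on $\bar S$ for $\ba\gg0$. By the Enriques--Severi--Zariski lemma, the sections of a given reflexive sheaf on $\bar S$ are spanned by its sections on $X$ for $\ba\gg0$.

(1) Only characteristic $p$ needs an argument, and we use the canonical connection as in \cite{SB,L1,L2}. Fix $c\ge1$ such that $\Omega_X$ is a subbundle of a sum of copies of $\cO(cH)$. Harder--Narasimhan filtrations commute with field extensions \cite{HL}, so we may work on $S$. Let $\cF$ be semistable, and let $\cF_i$ be a nonzero proper term of the Harder--Narasimhan filtration of $F^*\cF$. By Cartier descent, the canonical connection induces a nonzero linear map $\cF_i\to(F^*\cF/\cF_i)\otimes\Omega_{S/k}$. By \eqref{omega}, consecutive slopes of $F^*\cF$ differ by at most $cH^n$. Hence every torsion free $\cF$ of rank $\rho$ satisfies
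\[
\mu_{\max}(F^*\cF)\le p\,\mu_{\max}(\cF)+\rho cH^n,
\qquad
L_{\max}(\cF)\le\mu_{\max}(\cF)+\rho cH^n .
\]
Choose $e$ with $c\dim V\le p^e\delta$, and apply this to $F^{e*}P(V)|_S$, which is semistable for $\ba\gg0$.

(2) A nonzero section gives a nonzero map from $N^{-1}$ to $P(V_i)|_{\bar S}$ for some composition factor $V_i$ of $V$. The target is stable of slope $0$, so $\dim V_i=1$ and the map is an isomorphism. Our section is thus a section of $P(V\otimes V_i^*)$ on $\bar S$. It is a linear combination of sections on $X$, and Lemma \ref{mono}(2) applies.
\end{proof}

\section{From divisors to curves}

In this section the ground field is any algebraically closed field. We use the continuity of the volume, the Khovanskii--Teissier inequalities, and Siu's inequality
\[
\vol(B_1-B_2)\ge B_1^d-dB_1^{d-1}B_2
\]
for nef classes on a $d$-dimensional projective variety \cite[\S\S1.6, 2.2]{La}. We also use Fujita approximation, proved in all characteristics in \cite{Ta}: on a suitable birational model, a big class is the sum of an effective class and an ample class of nearly the same volume.

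\begin{lemm}\label{hodge}
Let $Z$ be a projective variety of dimension $d\ge2$ and let $A\in N^1(Z)_\RR$ be ample. Then the form $(\lambda,\lambda')\mapsto A^{d-2}\lambda\lambda'$ is nondegenerate.
\end{lemm}

\begin{proof}
By the Hodge index theorem the form is negative semidefinite on $A^\perp$, and it is nondegenerate if $d=2$. Let $d\ge3$ and let $\lambda$ be in the kernel. Write $A=\sum c_iH_i$, where $c_i>0$ and the $H_i$ are irreducible ample divisors containing a given curve. On $H_i$ the class $\lambda$ is orthogonal to $A$, so $A^{d-3}\lambda^2H_i\le0$. The weighted sum of these numbers is zero, so each is zero. Thus $\lambda$ is in the kernel of the form on $H_i$. By induction it has degree zero on the given curve.
\end{proof}

\begin{prop}\label{curves}
Let $Z$ be a smooth projective variety of dimension $d\ge2$. Let $\Lambda\subset N^1(Z)_\RR$ be a rational subspace containing no nonzero pseudoeffective class. Then there are a projective birational morphism $Z'\to Z$ and ample divisors $A_1,A_2$ on $Z'$ such that
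\[
A_1^{d-2}A_2\,\lambda=0\qquad\text{for all }\lambda\in\Lambda .
\]
\end{prop}

\begin{proof}
We may assume $\Lambda\ne0$. Fix an ample class $A_0$ and put $v(\lambda)=\vol(A_0+\lambda)$. The set $\Omega\subset\Lambda$ where $v>0$ is an open convex neighborhood of $0$, and it is bounded by hypothesis. Let $\Pi=\theta\bar\Omega$, with $\theta<1$ so close to $1$ that $v\le A_0^d/2$ on $\partial\Pi$. Note that $v$ has a positive lower bound on $\Pi$. Fix an ample class $\omega$ such that $\omega\pm L$ is nef for all $L\in A_0+\Pi$.

Let $\lambda\in\partial\Pi$, $L=A_0+\lambda$ and $\epsilon>0$. Call a nef class $A$ on a model $Z'\to Z$ \emph{good for $\lambda$} if $L-A$ is big and $A^d>v(\lambda)-\epsilon$. Good classes exist by Fujita approximation. On a fixed model they form a convex set, since $(A^d)^{1/d}$ is concave. A class which is good for $\lambda$ is good for all nearby $\lambda$.

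Let $A$ be good for $\lambda$. Apply Siu's inequality to $A+t(L+\omega)$ and $t\omega$ for $0<t\le1$. We get
\[
(1+t)^dv(\lambda)\ge\vol(A+tL)\ge A^d+dtA^{d-1}L-Ct^2 .
\]
Here $C$ depends only on $d$ and $\omega^d$, since $A$, $L+\omega$ and $\omega$ are nef and at most $2\omega$ in the pseudoeffective order. Taking $t=\sqrt\epsilon$ gives $A^{d-1}L\le v(\lambda)+C'\sqrt\epsilon$, with $C'$ independent of $\lambda$ and $A$. On the other hand, the Khovanskii--Teissier inequality gives
\[
A^{d-1}A_0\ge(v(\lambda)-\epsilon)^{1-1/d}(2v(\lambda))^{1/d}.
\]
So we can fix $\epsilon$ such that $A^{d-1}\lambda<0$ whenever $A$ is good for $\lambda\in\partial\Pi$.

By compactness, finitely many good classes suffice for all of $\partial\Pi$, and we pull them back to a common model $Z'$. A partition of unity yields a continuous family of nef classes $A(\lambda)$ with $A(\lambda)^{d-1}\lambda<0$ on $\partial\Pi$. Add a small ample class, and extend the family to a continuous map from $\Pi$ to the ample cone of $Z'$. Consider
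\[
\Pi\to\Lambda^*,\qquad\lambda\mapsto A(\lambda)^{d-1}|_\Lambda .
\]
Identify $\Lambda^*$ with $\Lambda$ by an inner product. On $\partial\Pi$ this map is homotopic to $\lambda\mapsto-\lambda$ through nowhere vanishing maps, so it has a zero in $\Pi$. Thus there is a real ample class $A$ with $A^{d-1}|_\Lambda=0$.

By Lemma \ref{hodge}, the linear map $N^1(Z')_\RR\to\Lambda^*$ given by $B\mapsto A^{d-2}B$ is surjective. If $A_1$ is rational and close to $A$, the kernel of $B\mapsto A_1^{d-2}B$ is therefore a rational subspace passing close to $A$. It contains a rational ample class $A_2$, and we clear denominators.
\end{proof}

\begin{rema}\label{points}
By Bertini's irreducibility theorem, general members of large multiples of $A_1$ and $A_2$ through any finite subset of $Z'$ cut out an irreducible curve. This curve has degree zero on $\Lambda$.
\end{rema}

\section{From flag bundles to restriction theorems}

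We return to the notation of \S2. We first define a flag bundle $Z$ and a space $\Lambda$ of divisor classes on it. Next we bound the heights of subvarieties from below. We then use multiplicity loci to check the hypothesis of Proposition \ref{curves}.

\subsection{Flag bundles}
Write the adjoint group of $G$ as a product $\prod G_\nu$ of simple groups, with Lie algebras $\fg_\nu$. By (F2),
\[
\Delta_\nu:=c_2(P(\fg_\nu))H^{n-2}\ge0 .
\]
Call $G_\nu$ \emph{flat} if $\Delta_\nu=0$. Let $Q_0\subset G$ be the preimage of the product of the flat factors and of Borel subgroups of the other factors. Put $Z=P/Q_0$, a flag bundle over $U$.

For a parabolic subgroup $Q\supset Q_0$, a \emph{weight} is a character of $Q$ which is trivial on the center of $G$. We identify it with a line bundle on $P/Q$, with the sign for which dominant weights are nef on the fibers. Choose a rational lift of $N^1(X)_\RR$ to $\Pic(X)_\RR$, and put
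\[
\Lambda=\{\xi+M\ :\ \xi\text{ a real weight of }Q_0,\ M\in N^1(X)_\RR,\ MH^{n-1}=0\}.
\]
Every character of $Q_0$ has a multiple which is the sum of a weight and a character of $G$. By Lemma \ref{mono}(1), its numerical class lies in $\Lambda$.

\begin{lemm}\label{good}
Let $\Gamma\to Z$ be a map from a smooth projective curve, possibly over an algebraically closed extension of $k$. If $\Lambda$ has degree zero on $\Gamma$, then $E$ is strongly semistable on $\Gamma$.
\end{lemm}

\begin{proof}
The map gives a $Q_0$-bundle $P_\Gamma$ on which all characters have degree zero. If $V$ is an irreducible $Q_0$-module, then $\End V$ is a module for the product of the flat factors. So $P(\End V)$ is defined on $U$. By the splitting principle, its $\ch_2$ is given by a Weyl-invariant quadratic form, and hence is a combination of the $\ch_2(P(\fg_\nu))$ with $G_\nu$ flat. By (F2), $P(\End V)$ is nef. Since $P_\Gamma(V)$ has degree zero, it is nef by (F3). Now $\End E|_\Gamma=P_\Gamma(\mathfrak{gl}_r)$ is an iterated extension of such bundles, so it is nef.
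\end{proof}

Until the end of \S\ref{mult}, fix a proper parabolic subgroup $Q\supset Q_0$. Let $\pi:Y=P/Q\to U$ be the projection, $m=\dim G/Q$, and $Y_S=Y\times_US$. Fix a class $D=\xi+M$, where $\xi$ is a $\pi$-ample real weight of $Q$ and $MH^{n-1}=0$. Brackets of classes coming from $Y$ do not depend on $\ba$.

\begin{lemm}\label{numbers}
On $Y_S$ we have $\langle D^{m+1}H\rangle=0$ and $\langle D^{m+2}\rangle<0$.
\end{lemm}

\begin{proof}
Let $v>0$ be the degree of $\xi^m$ on a fiber. Suppose first that $\xi$ is integral. Then $\pi_*\cO(b\xi)=P(V_b)$, where $V_b=H^0(G/Q,b\xi)$ has the character given by Weyl's formula. So $c_1(P(V_b))=0$, and the formula for the Dynkin index gives
\[
\ch_2(P(V_b))=\dim V_b\sum_\nu\frac{b^2|\xi_\nu|^2+O(b)}{\dim G_\nu}\,\ch_2(P(\fg_\nu)).
\]
Here $\xi_\nu$ is the component of $\xi$ on $G_\nu$, and the norm comes from the Killing form of the complex Lie algebra of the same type. Compare the leading terms in $b$ with those in the Grothendieck--Riemann--Roch formula. We obtain $\pi_*\xi^{m+1}=0$ and
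\[
\langle D^{m+2}\rangle=(m+1)(m+2)\,v\Big(\tfrac12M^2H^{n-2}-\sum_\nu\frac{|\xi_\nu|^2}{\dim G_\nu}\Delta_\nu\Big).
\]
These identities are polynomial in $\xi$, so they hold for real weights. The first one gives $\langle D^{m+1}H\rangle=0$. In the second, $M^2H^{n-2}\le0$ by the Hodge index theorem, and $\xi$ is nonzero and supported on factors with $\Delta_\nu>0$.
\end{proof}

\subsection{Heights}
The next lemma uses the Chow form as in \cite{CH,Bo}. Subvarieties of $Y_S$ are integral and defined over $K$.

\begin{lemm}\label{height}
Fix $\delta>0$, a number $u_0$, and a finite set of $\pi$-very ample weights. Let $\ba\gg0$. Then the following hold for every subvariety $W\subset Y_S$ of dimension $w+2$ with $\dim\pi(W)\ge1$, and all weights $\eta,\eta_0,\dots,\eta_w$ in the set.
\begin{enumerate}
\item $\langle(\eta_0+\delta H)\cdots(\eta_w+\delta H)\cdot H\cdot W\rangle\ge0$.
\item Suppose that $\pi(W)$ is a curve, or that $W\ne Y_S$ dominates $S$ and its generic fiber has $\eta$-degree at most $u_0$. Then $\langle\eta^{w+1}H\cdot W\rangle\ge1$.
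\end{enumerate}
\end{lemm}

\begin{proof}
If $\pi(W)$ is a curve, both numbers are positive multiples of its degree, and the second is an integer by \eqref{integer}. So assume that $W$ dominates $S$.

Put $V_j=H^0(G/Q,\eta_j)$. Let $\mathbf P\to S$ be the fiber product of the bundles of lines in the $P(V_j)$, with hyperplane classes $\zeta_j$. Consider the variety of tuples $(y,s_0,\dots,s_w)\in W\times_S\mathbf P$ with $s_j(y)=0$ for all $j$. It is a product of projective bundles over $W$, and its class is $\prod(\eta_j+\zeta_j)$. Its push-forward to $\mathbf P$ is an effective divisor of class
\[
\sum_j d_j\zeta_j+N,\qquad N=\pi_*(\eta_0\cdots\eta_w\cdot W)\in\Pic S .
\]
Here $d_j>0$ is the degree of $\prod_{i\ne j}\eta_i$ on the generic fiber of $W$. The equation of this divisor is a nonzero section $\Phi$ of $P(\bigotimes_j\Sym^{d_j}V_j^*)\otimes N$. By (F1) and Lemma \ref{surface}(1),
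\[
\langle N\cdot H\rangle+\delta H^n\sum_jd_j\ge0 .
\]
This is (1).

For (2), take all $\eta_j=\eta$. If the inequality fails, then $\langle N\cdot H\rangle\le0$ by \eqref{integer}. Since $d_j\le u_0$, only finitely many modules occur, and Lemma \ref{surface}(2) shows that $\Phi$ is $G'$-invariant. Over the geometric generic point $x$ of $S$, the set $W_x$ consists of the points $y$ such that $\Phi$ vanishes on all tuples of sections vanishing at $y$. So $W_x$ is $G'$-invariant. As $G'$ acts transitively on $G/Q$, we get $W=Y_S$, a contradiction.
\end{proof}

\subsection{Multiplicity loci}\label{mult}
We now differentiate sections, in the manner of \cite{De,EKL}. We also differentiate in the direction of the parameters of $S$, which makes the estimates independent of $\ba$.

Choose a very ample class $A=\eta_1+cH$ on $Y$, where $\eta_1$ is a $\pi$-very ample weight and $c\ge1$. Replacing $A$ by a multiple, we may assume that $T_Y(A)$ and $\cO_Y(A-H)$ are globally generated.

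\begin{lemm}\label{jets}
Let $s$ be a nonzero section of $\cO(L)$ on $Y_S$ and let $\ell\ge0$ be an integer. There is an ideal sheaf $\cJ$ with zero set $\{y:\ord_ys>\ell\}$, such that $\ord_y\cJ\ge\ord_ys-\ell$ for all $y$, and such that $\cJ^t\otimes\cO(tL+t(\ell+1)A)$ is globally generated for large $t$.
\end{lemm}

\begin{proof}
The scheme $Y_S$ is a localization of a smooth $k$-variety. Let $\cP$ be the bundle of principal parts of order $\ell$ of $\cO(L)$ relative to $k$. Let $\cJ$ be the image of the map $\cP^*\to\cO$ given by the jet of $s$. Since $k$ is perfect, $\cJ$ has the stated zero set and orders.

The bundle $\Omega_{Y_S/k}$ is an extension of $\Omega_{S/X}$ by $\Omega_Y$, and both are subbundles of sums of copies of $\cO(A)$. So $\cP$ has a filtration whose quotients are subbundles of sums of copies of $\cO(L+iA)$ with $i\le\ell$. Hence $\cP^*(L+(\ell+1)A)$ is an iterated extension of ample bundles, and is ample. Its high symmetric powers are globally generated and surject onto the sheaves in the statement.
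\end{proof}

\begin{prop}\label{key}
There is $\tau>0$ such that $D+\tau A$ is not pseudoeffective on $Y_S$ for $\ba\gg0$.
\end{prop}

\begin{proof}
We begin by choosing constants, all independent of $\ba$. Put $d=m+2=\dim Y_S$. Write $\xi=\sum_{j\ge1}c_j\eta_j$ with $\pi$-very ample weights $\eta_j$, where $\eta_1$ is as above, all $c_j>0$, and $c_1\le1$. By Lemma \ref{numbers}, there is $C>0$ such that
\[
\langle(D+2\sigma A)^{d-1}H\rangle\le C\sigma,\qquad
\langle(D+2\sigma A)^{d-2}H^2\rangle\le C\qquad(0\le\sigma\le1).
\]
Choose rational numbers $1>\sigma_{d-1}>\dots>\sigma_0>0$, in this order, such that
\begin{equation}\label{sigma}
\langle(D+2\sigma_{d-1}A)^d\rangle<0,\qquad
\sigma_i\le\sigma_{i+1}/2,\qquad
C\sigma_i<(c_1\sigma_{i+1}/2)^d .
\end{equation}
Put $\tau=\sigma_0/4$, $u_0=C(c_1\sigma_0)^{-d}$ and $\delta=2\sigma_0/(2+\sum c_j)$. Take $\ba\gg0$ so that Lemma \ref{height} holds for $\delta$, $u_0$ and the $\eta_j$.

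Suppose that $D+\tau A$ is pseudoeffective. Then there are a divisor $L$ with a nonzero section $s$, and an integer $b>0$, such that $D+2\tau A-L/b$ is ample. Replacing $s$ by a power, we may assume that all $b\sigma_i$ are integers and that $1/b<\sigma_0/2$. Put
\[
\Sigma_i=\{y:\ord_ys>b\sigma_i\},\qquad B_i=D+2\sigma_iA .
\]
The class $B_i-(L+(b\sigma_i+1)A)/b$ is ample. So Lemma \ref{jets} gives the following.

\smallskip
$(*)$ Given finitely many subvarieties not contained in $\Sigma_i$, there is an effective $\RR$-divisor $\Theta\equiv B_i$ which contains none of them and satisfies $\ord_y\Theta\ge b^{-1}\ord_ys-\sigma_i$ for all $y$.
\smallskip

By \eqref{sigma}, $B_{d-1}$ is not nef, so it is negative on some curve $\Gamma$. This curve lies in $\Sigma_{d-1}$ by $(*)$. It is not contracted by $\pi$, since $B_{d-1}$ is $\pi$-ample. Choose irreducible components $W_i$ of $\Sigma_i$ with
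\[
\Gamma\subset W_{d-1}\subset\dots\subset W_0\subsetneq Y_S .
\]
For dimension reasons $W_i=W_{i+1}$ for some $i$. Put $W=W_i$ and $B=B_i$.

For a subvariety $W'\supset W$, put $h(W')=\langle B^{\dim W'-1}H\cdot W'\rangle$, and extend $h$ linearly to cycles. By the choice of $\delta$,
\[
B=\sum_jc_j'(\eta_j+\delta H)+M+tH,\qquad c_j'\ge c_j,\quad t\ge0 .
\]
Expand $h(W')$ accordingly. The terms involving $M$ vanish because $\langle MH\rangle=0$ and $\dim S=2$. The terms involving $tH$ are nonnegative, and so are the remaining terms by Lemma \ref{height}(1). Hence
\begin{equation}\label{lower}
h(W')\ge0,\qquad h(W)\ge c_1^{\dim W-1}\langle\eta_1^{\dim W-1}H\cdot W\rangle .
\end{equation}

We now cut down to $W$, starting from $\cZ_0=Y_S$. Suppose that $\cZ_j$ is an effective real cycle of codimension $j$ whose components strictly contain $W$. None of them lies in $\Sigma_i$, because $W$ is a component of $\Sigma_i$. Choose $\Theta$ as in $(*)$ for these components. Let $\cZ_{j+1}$ be the part of $\Theta\cdot\cZ_j$ whose components contain $W$. Since $W\subset\Sigma_{i+1}$, the multiplicity along $W$ is multiplied at each step by at least $\sigma_{i+1}-\sigma_i\ge\sigma_{i+1}/2$. The process ends with a cycle $\gamma W$, where
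\[
\gamma\ge(\sigma_{i+1}/2)^d\ge\sigma_0^d .
\]
We have $h(\Theta\cdot\cZ_j)=h(\cZ_j)$. The discarded components have $h\ge0$: the argument for \eqref{lower} applies to every subvariety not contracted to a point by $\pi$, and contracted ones have $h=0$. Therefore
\begin{equation}\label{upper}
\gamma\,h(W)\le h(Y_S)\le C\sigma_i .
\end{equation}
If $W$ dominates $S$, the same argument with $H^2$ in place of $H$ gives $\gamma\langle B^{\dim W-2}H^2\cdot W\rangle\le C$. In that case the generic fiber of $W$ has $\eta_1$-degree at most $u_0$.

So Lemma \ref{height}(2) applies whether or not $W$ dominates $S$, and \eqref{lower} gives $h(W)\ge c_1^d$. Together with \eqref{upper}, this contradicts \eqref{sigma}.
\end{proof}

\subsection{Curves}

\begin{coro}\label{psef}
Let $\ba\gg0$. No nonzero class in $\Lambda$ is pseudoeffective on $Z_S$. The same holds on $Z_{\bar S}$ for the space $\bar\Lambda$ spanned by the weights and the classes $M\in N^1(\bar S)_\RR$ with $MH=0$.
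\end{coro}

\begin{proof}
The unit sphere of $\Lambda$ is compact. So for the first assertion it suffices to find, for each nonzero $D=\xi+M\in\Lambda$, a neighborhood which contains no pseudoeffective class when $\ba\gg0$.

If $\xi$ is not dominant, this is seen on the generic fiber, because pseudoeffective classes on $G/Q_0$ are nef. Otherwise $\xi$ is the pull-back of a relatively ample weight by a projection $q:Z\to Y=P/Q$. If $Q\ne G$, Proposition \ref{key} gives an ample class $A$ on $Y$ and $\tau>0$ such that $D+\tau A$ is not pseudoeffective on $Y_S$. If $Q=G$, then $D=M$ and the same holds with $A=H$, since $M(H+\epsilon M)H^{n-2}<0$ for small $\epsilon>0$.

Let $j$ be the relative dimension of $q$, and let $A_Z$ be ample on $Z$. Consider the linear map $D'\mapsto q_*(D'A_Z^j)$, divided by the degree of $A_Z^j$ on a fiber of $q$. It is independent of $\ba$, sends $D$ to $D$, and preserves pseudoeffectivity over $S$. For $D'$ near $D$, the difference between $D+\tau A$ and the image of $D'$ is ample. So $D'$ is not pseudoeffective.

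Now let $\xi+M\in\bar\Lambda$ be pseudoeffective. It is defined over a finite extension of $K$. Its push-forward to $Z_S$ is a positive multiple of $\xi+M'$, where $M'$ has degree zero and comes from $X$. Hence $\xi=0$. Then $M$ is pseudoeffective of degree zero on $\bar S$, so $M=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By (F3), strong semistability on a curve can be tested after a finite cover. It is also preserved by extensions of bundles of equal slope. So we may replace $E$ by the direct sum of the given quotients, and then make the replacements of Lemma \ref{mono}. Now $U=X$ and $Z$ is projective. A pseudoeffective class on $Z$ is pseudoeffective on $Z_S$, so by Corollary \ref{psef} the space $\Lambda$ satisfies the hypothesis of Proposition \ref{curves}.

Choose points of $Z'$ over the given points, and an irreducible curve $\Gamma$ through them as in Remark \ref{points}. Since $H\cdot\Gamma>0$, its image $C\subset X$ is a curve. This curve has degree zero on every $M$ with $MH^{n-1}=0$, so it is numerically proportional to $H^{n-1}$. By Lemma \ref{good}, $E$ is strongly semistable on its normalization. Over $\Fp$, pass to a cover on which $r$ divides the degree of $E$, twist to degree zero, and apply (F3).
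\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Choose a Frobenius pull-back of $E$ with the largest number of Jordan--H\"older factors. These factors are strongly stable. The generic curve avoids every subset of codimension two, so we may replace $E$ by the direct sum of their double duals. Make the replacements of Lemma \ref{mono}, and let $X_0$ be the original variety. Take $\ba\gg0$, and let $\bar S_0\subset(X_0)_{\bar K}$ be the image of $\bar S$.

Apply Proposition \ref{curves} to $Z_{\bar S}$ and $\bar\Lambda$. Let $\Sigma\subset Z'$ be an integral surface cut out by multiples of $A_1$. The map $\rho:\Sigma\to\bar S_0$ is generically finite, and $\rho_*A_2$ is numerically a positive multiple of $H$. After multiplying $A_2$, we have $\rho_*A_2-bH\in\Pic^0(\bar S_0)$ for some integer $b>0$. This group is divisible, so after adding a suitable element of it to $A_2$ we get $\rho_*A_2\sim bH$.

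An irreducible member of a large multiple of $A_2$ on $\Sigma$ therefore maps onto a curve $C$ which is the support of a hypersurface section of $\bar S_0$, say of degree $a_{n-1}$. By Lemma \ref{good}, $\End E$ is nef on $C$. Put $m_0=a_1\cdots a_{n-1}$. Taking powers of the equations, we see that $C$ is the support of a complete intersection of any degrees $m_i$ divisible by $m_0$. In a proper family over an irreducible base, nefness on one fiber implies nefness on the generic fiber, by openness of ampleness. So $\End E$ is nef on the generic complete intersection, and we conclude by (F3). The last assertion follows from openness of semistability for each $F^{e*}E$.
\end{proof}

\section{Reduction modulo $p$}

In this section $k=\CC$. When there are no flat factors, the curves of \S4 carry a structure which survives reduction.

\begin{prop}\label{flag}
Let $X$ be a smooth projective surface whose fundamental group satisfies the hypothesis of Theorem \ref{thmC}, and let $E$ be a stable vector bundle. There is a nonconstant map $f:C\to X$ from a smooth projective curve, with $f_*C$ numerically proportional to $H$, such that $f^*E$ is an iterated extension of line bundles of equal degree.
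\end{prop}

\begin{proof}
By inducing representations, we see that the hypothesis on $\pi_1(X)$ passes to subgroups of finite index. So we may apply Lemma \ref{mono}.

Suppose that $G_\nu$ is flat. Then $P(\fg_\nu)$ is stable with vanishing Chern classes, so it comes from a unitary representation \cite{Do}. By hypothesis it splits into line bundles on a finite \'etale cover. This contradicts Lemma \ref{mono}(3). So there are no flat factors, and $Q_0$ is a Borel subgroup.

Let $C$ be the normalization of a curve provided by Corollary \ref{psef}, Proposition \ref{curves} and Remark \ref{points}. By the Lie--Kolchin theorem $Q_0$ fixes a full flag in $\CC^r$, which gives a full flag in $f^*E$. The ratios of its successive quotients are associated with characters of $Q_0$, and so have degree zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
We may enlarge and localize $R$. It suffices to treat the double duals of the Jordan--H\"older factors, so assume that $E$ is stable and reflexive. By (F4), it restricts to a stable vector bundle on a general complete intersection surface of large degrees. This surface has the same fundamental group by the Lefschetz theorem. In any characteristic, a sheaf which is locally free and semistable along one such surface is semistable along a general one, and hence is semistable. So we may assume that $n=2$.

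Spread out the curve and the flag of Proposition \ref{flag}. The relation $f_*C\equiv cH$ persists on the geometric fibers: by the Hodge index theorem it amounts to the vanishing of $(f_*C-cH)H$ and $(f_*C-cH)^2$. On a fiber of characteristic $p$, let $\cF\subset F^{e*}E$ be a saturated subsheaf of rank $j>0$. The map $\det\cF\to\bigwedge^jF^{e*}E$ vanishes at finitely many points, so its pull-back to $C$ is nonzero. On $C$ the target is an iterated extension of line bundles of degree $jp^ec\,\mu(E)$. Hence $\mu(\cF)\le p^e\mu(E)$.
\end{proof}

\begin{exam}
Let $X$ be a complex projective manifold of dimension at least two with numerically trivial canonical class. Its tangent bundle is semistable for every polarization by Yau's theorem, and $\pi_1(X)$ is virtually abelian by the Beauville--Bogomolov decomposition. So for each polarization, $T_X$ is strongly semistable modulo almost all primes.
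\end{exam}

\begin{thebibliography}{BDPP}

\bibitem[BK]{BK} V. Balaji and J. Koll\'ar, \emph{Holonomy groups of stable vector bundles}, Publ. Res. Inst. Math. Sci. 44 (2008).

\bibitem[BP]{BP} V. Balaji and A. J. Parameswaran, \emph{An analogue of the Narasimhan--Seshadri theorem in higher dimensions and some applications}, J. Topol. 4 (2011).

\bibitem[Be]{Be} O. Benoist, \emph{Complete families of smooth space curves and strong semistability}, Math. Nachr. 289 (2016).

\bibitem[Bo]{Bo} J.-B. Bost, \emph{Semi-stability and heights of cycles}, Invent. Math. 118 (1994).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[Br1]{Br1} H. Brenner, \emph{There is no Bogomolov type restriction theorem for strong semistability in positive characteristic}, Proc. Amer. Math. Soc. 133 (2005).

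\bibitem[Br2]{Br2} H. Brenner, \emph{On a problem of Miyaoka}, in Number fields and function fields---two parallel worlds, Progr. Math. 239, Birkh\"auser, 2005.

\bibitem[CH]{CH} M. Cornalba and J. Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).

\bibitem[De]{De} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[Do]{Do} S. K. Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50 (1985).

\bibitem[Dr]{Dr} S. Druel, \emph{A decomposition theorem for singular spaces with trivial canonical class of dimension at most five}, Invent. Math. 211 (2018).

\bibitem[EKL]{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

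\bibitem[HP]{HP} A. H\"oring and T. Peternell, \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. 216 (2019).

\bibitem[HL]{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[LS]{LS} H. Lange and U. Stuhler, \emph{Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe}, Math. Z. 156 (1977).

\bibitem[L1]{L1} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem[L2]{L2} A. Langer, \emph{A note on restriction theorems for semistable sheaves}, Math. Res. Lett. 17 (2010).

\bibitem[L3]{L3} A. Langer, \emph{On the S-fundamental group scheme}, Ann. Inst. Fourier 61 (2011).

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[Ma]{Ma} M. Maruyama, \emph{Boundedness of semi-stable sheaves of small ranks}, Nagoya Math. J. 78 (1980).

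\bibitem[MR]{MR} V. B. Mehta and A. Ramanathan, \emph{Semistable sheaves on projective varieties and their restriction to curves}, Math. Ann. 258 (1982).

\bibitem[Mi]{Mi} Y. Miyaoka, \emph{The Chern classes and Kodaira dimension of a minimal variety}, in Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math. 10, 1987.

\bibitem[Na]{Na} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.

\bibitem[RR]{RR} S. Ramanan and A. Ramanathan, \emph{Some remarks on the instability flag}, T\^ohoku Math. J. 36 (1984).

\bibitem[SB]{SB} N. I. Shepherd-Barron, \emph{Semi-stability and reduction mod $p$}, Topology 37 (1998).

\bibitem[Ta]{Ta} S. Takagi, \emph{Fujita's approximation theorem in positive characteristics}, J. Math. Kyoto Univ. 47 (2007).

\bibitem[Tr]{Tr} V. Trivedi, \emph{Restriction theorems for homogeneous bundles}, J. Algebra 324 (2010).

\end{thebibliography}

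\end{document}
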